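\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathtools}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}{Conjecture}
\newtheorem{rem}{Remark}[section]
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\h}{{\rm h}}
\newcommand{\e}{{\rm e}}

\begin{document}
\title[Linear forms in two logarithms and Pillai's conjecture]
{A gap principle for linear forms in two logarithms and its application to Pillai's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pillai's conjecture asserts that a given positive integer is a difference $a^x-b^y$ of perfect powers in only finitely many ways.
Baker's method confirms this for the solutions with $\max\{a^x,b^y\}\le C^{xy}$, provided that $C$ is very close to $1$.
We prove it for every $C$, in the sharp quantitative form conjectured by Lang and Waldschmidt, and we bound the number of coprime exceptions with large exponents by a power of $C$.
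In the same range we prove that, for fixed $c$, the equation $a^x+b^y=c^z$ has only finitely many solutions with $a,b$ coprime and $a,b,x,y>1$.
We also show that Mahler's theorem on the fractional parts of $(r/s)^n$ holds uniformly when $r/s$ ranges over a bounded interval.
These results come from a gap principle which compares two small linear forms in two logarithms having unrelated bases and coefficients.
It implies that the constant in the classical lower bounds for such forms, complex or $p$-adic, can be replaced by any $\varepsilon>0$ once both heights are large and the usual parameter $b'$ is bounded.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

This paper has two aims.
One is to prove Pillai's conjecture throughout the range in which each base is at most exponential in the opposite exponent, without fixing any of the four unknowns.
The other is to present the estimate behind this result, which improves the dependence on the heights in the lower bounds for linear forms in two logarithms by an unbounded factor.

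The following problem was raised by Pillai \cite{Pi} in 1936.

\begin{conj}[Pillai's conjecture]\label{conj-pillai}
Let $c$ be a positive integer.
Then the equation
\begin{equation}\label{eq-pillai}
a^x-b^y=c
\end{equation}
has only finitely many solutions in integers $a,b,x,y>1.$
\end{conj}

The only value of $c$ for which this is known is $c=1$, where Tijdeman \cite{Ti} proved the finiteness and Mih\u{a}ilescu \cite{Mih} found all solutions.
For general $c$, finiteness is known when one of the four unknowns is fixed (cf.~\cite{BiBuMi}, \cite[Ch.\,12]{ShTi}, and \cite{Bu2} for recent quantitative results).
When both bases are fixed, there are sharp estimates of the number of solutions.
For these we refer to Bennett \cite{Be} and to the paper of Miyazaki, Scott and Styer \cite{MSS}, which was the starting point of the present work.

Throughout, we write
\[
N=\max\{a^x,b^y\}.
\]
The expected size of the gap between two perfect powers is given by a conjecture of Lang and Waldschmidt (cf.~\cite[Introduction to Chs.\,X and XI]{Lang}, \cite[Sec.\,3]{Wa2}), which is also a consequence of the $abc$ conjecture.

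\begin{conj}\label{conj-LW}
Let $\varepsilon>0.$
Then the inequality
\begin{equation}\label{ineq-LW}
0<|a^x-b^y|<N^{\,1-\frac1x-\frac1y-\varepsilon}
\end{equation}
has only finitely many solutions in integers $a,b,x,y>1.$
\end{conj}

When all four unknowns vary, a solution is naturally measured by the real number
\[
\xi=N^{1/(xy)},
\]
since $a$ is close to $\xi^y$ and $b$ is close to $\xi^x$.
Baker's method shows that $\xi$ cannot be too close to $1$.
An explicit statement is the following (cf.~\cite[Sec.\,3]{Wa2}).

\begin{prop}\label{prop-known}
If $a,b,x,y>1$ and $0<a^x-b^y<a^{x/2},$ then $x<W\log b$ and $y<W\log a,$ where $W=1.37\cdot10^{12}.$
\end{prop}

Thus Conjecture \ref{conj-pillai} holds in the range $\xi\le\e^{1/W}$.
Later estimates, such as those of Laurent \cite{La2}, reduce the value of $W$.
However, they all bound $\log|x\log a-y\log b|$ from below by a negative multiple of $\log a\,\log b$, and this product is about $\log\xi\,\log N$.
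Hence, as soon as $\xi$ exceeds a constant slightly greater than $1$, they say less than the trivial inequality $|a^x-b^y|\ge1$.
Our first theorem allows any bound on $\xi$.

\begin{thm}\label{th-pillai}
Let $C>1$ and $\varepsilon>0.$
Then inequality \eqref{ineq-LW} has only finitely many solutions in integers $a,b,x,y>1$ with $N\le C^{xy}.$
In particular, for each positive integer $c,$ equation \eqref{eq-pillai} has only finitely many solutions with $a,b,x,y>1$ and $a\le C^{y}.$
\end{thm}

The proof does not bound the size of the solutions.
It does bound the number of coprime solutions with large exponents, independently of the exponents and of the difference $a^x-b^y$.

\begin{thm}\label{th-count}
For each $\delta$ with $0<\delta<1$ there is an effectively computable number $\kappa=\kappa(\delta)$ with the following property.
For any $C\ge2,$ there are at most $C^{\kappa}$ pairs $\{a^x,b^y\}$ of relatively prime perfect powers greater than $1$ such that
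\[
|a^x-b^y|\le N^{1-\delta},\qquad \min\{x,y\}\ge\kappa,\qquad N\le C^{xy}.
\]
\end{thm}

We next consider the equation
\begin{equation}\label{eq-abc}
a^x+b^y=c^z
\end{equation}
with $c$ fixed.
In \cite{MSS} the question is how many solutions a single pair $(a,b)$ can have.
The Fermat--Catalan conjecture predicts that there are only finitely many solutions in total with $\gcd(a,b)=1$, $\min\{a,b,x,y\}>1$ and $(x,y)\ne(2,2)$.
As for equation \eqref{eq-pillai}, this is known when one of $a,b,x,y$ is fixed (cf.~\cite[Ch.\,12]{ShTi}), and it follows from $p$-adic linear forms in logarithms when $\xi$ is close enough to $1$.

\begin{thm}\label{th-abc}
Let $C>1,$ and let $S$ be a finite set of primes.
Then there are only finitely many quadruples of integers $a,b,x,y>1$ with $\gcd(a,b)=1$ and $N\le C^{xy}$ such that $a^x+b^y$ or $a^x-b^y$ has all of its prime factors in $S.$
In particular, for each fixed $c,$ equation \eqref{eq-abc} has only finitely many solutions $(a,b,x,y,z)$ of this kind.
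\end{thm}

Our third application concerns the distance $\|\cdot\|$ to the nearest integer.
Mahler \cite{Ma} proved that, if $r>s\ge2$ are coprime and $\varepsilon>0$, then $\|(r/s)^n\|>s^{-\varepsilon n}$ for all $n$ beyond a bound depending on $r$, $s$ and $\varepsilon$.
Effective results are known with $\varepsilon$ close to $1$, by Baker and Coates \cite{BaCo}, and with small $\varepsilon$ for special families of fractions (cf.~\cite[Sec.\,2.5]{Bu}).
We show that a single bound serves all fractions in a bounded interval.

\begin{thm}\label{th-mahler}
Let $C>1$ and $\varepsilon>0.$
Then there is a number $n_0,$ depending only on $C$ and $\varepsilon,$ such that
\[
\bigl\|(r/s)^n\bigr\|>s^{-\varepsilon n}
\]
for all $n\ge n_0$ and all relatively prime integers $r,s$ with $2\le s<r\le Cs.$
\end{thm}

Some restriction on $r/s$ is necessary, as the example $r=s^n+1$ shows.

Theorems \ref{th-pillai}, \ref{th-abc} and \ref{th-mahler} will be deduced from the following estimate, in which $\h$ denotes the absolute logarithmic height.

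\begin{thm}\label{th-logs}
Let $D$ be a positive integer and $\varepsilon>0.$
Let $\alpha_1,\alpha_2$ be nonzero algebraic numbers with $[\mathbb Q(\alpha_1,\alpha_2):\mathbb Q]\le D.$
Let $H_1,H_2$ be positive numbers with $H_j\ge\h(\alpha_j),$ and let $b_1,b_2$ be positive integers such that
\[
b':=\frac{b_1}{H_2}+\frac{b_2}{H_1}\le\frac1\varepsilon.
\]
Then the following hold.
\begin{itemize}
\item[\rm(i)]
Let $\log\alpha_j$ be complex logarithms with $|\log\alpha_j|\le H_j,$ and assume that $\varLambda:=b_1\log\alpha_1-b_2\log\alpha_2$ is nonzero.
If $\min\{H_1,H_2\}$ exceeds a constant depending only on $D$ and $\varepsilon,$ then
\[
\log|\varLambda|>-\varepsilon H_1H_2.
\]
\item[\rm(ii)]
Let $p$ be a prime, and regard $\alpha_1,\alpha_2$ as elements of $\mathbb C_p.$
Assume that $|\alpha_1|_p=|\alpha_2|_p=1$ and that $\alpha_1^{b_1}\alpha_2^{-b_2}$ is not a root of unity.
If $\min\{H_1,H_2\}$ exceeds a constant depending only on $D,\varepsilon$ and $p,$ then
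\[
\log\bigl|\alpha_1^{b_1}\alpha_2^{-b_2}-1\bigr|_p>-\varepsilon H_1H_2.
\]
\end{itemize}
\end{thm}

For rational numbers, the restriction on $b'$ in (i) can be traded for the customary factor $\log^2(3+b')$ (see Remark \ref{rem-allb}).
It is essential that both heights be large, as one sees from $n\log2-\log(2^n+1)$.

As far as we know, published bounds of smaller order than $H_1H_2$ require the numbers $\alpha_j$ to be close to $1$, following an idea of Shorey \cite{Sh}.
Theorem \ref{th-logs} has no such hypothesis.
It is complementary to the recent ineffective estimate of Chudnovsky \cite{Ch}, which gives the optimal dependence on the coefficients when the numbers $\alpha_j$ are fixed.

We stress that Theorems \ref{th-pillai}, \ref{th-abc}, \ref{th-mahler} and \ref{th-logs} are ineffective.
Conjecture \ref{conj-pillai} itself remains open, and so does the conjecture of Scott and Styer studied in \cite{MSS}.

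\section{Outline of the paper}\label{sec-outline}

The idea is easiest to describe for equation \eqref{eq-pillai}.
A solution with $\gcd(x,y)=1$ makes the real number $\xi$ behave like a rational number of small height, in the sense that every power $\xi^n$ is very well approximated by a rational number $a^rb^s$ with $ry+sx=n$.
If $\xi$ were close to $1$, Schneider's method would turn this into a contradiction.
In general it is not.
But if there are infinitely many solutions with $\xi\le C$, then two of them have $\xi_1/\xi_2$ as close to $1$ as we please, and this quotient again behaves like a rational number of small height.
We apply Schneider's method to the quotient.
As in Thue's method, the use of two hypothetical solutions is the source of the ineffectivity.

The difficulty is that the second solution may be vastly larger than the first, so that the error in the first approximation is not negligible.
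We expand in this error by means of a second additive variable.
This calls for a zero estimate in the plane, and it is there that the size of both exponents is used.

Section \ref{sec-notation} fixes notation, and Section \ref{sec-prep} contains three general lemmas.
The techniques there are classical: the interpolation determinants of Laurent \cite{La1}, the binomial polynomials of Fel'dman \cite{Fe}, and the simplest case of the zero estimate of Philippon \cite{Ph}.
The gap principle is stated in Section \ref{sec-gap1} and proved in Sections \ref{sec-gap1} and \ref{sec-gap2}.
Simultaneous linear forms were earlier applied to perfect powers by Loxton \cite{Lo}, but there all the powers lie in one short interval.
Theorem \ref{th-logs} follows in Section \ref{sec-logs}.
Up to that point no result on linear forms in logarithms is assumed.
After quoting known results in Section \ref{sec-tools}, we prove Theorems \ref{th-pillai} to \ref{th-mahler} in Sections \ref{sec-pillai} to \ref{sec-mahler}.
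The last section states an open problem.

\section{Notation}\label{sec-notation}

In Sections \ref{sec-prep} to \ref{sec-logs}, the letter $\Omega$ denotes either $\mathbb C$ with its usual absolute value, or $\mathbb C_p$ with the absolute value normalized by $|p|=1/p$.
In both cases we write $|\cdot|$ for this absolute value, and $|m|_\infty$ for the ordinary absolute value of an integer $m$.

If $\Omega=\mathbb C_p$, then $|1/j!|\le2^j$ for all $j$.
The exponential series converges for $|z|<1/2$, it satisfies $|\exp z-1|=|z|$ there, and its inverse is the logarithm.

For a nonzero algebraic number $\gamma\in\Omega$ of degree at most $D$, we have Liouville's inequality
\begin{equation}\label{ineq-liouville}
-D\,\h(\gamma)\le\log|\gamma|\le D\,\h(\gamma).
\end{equation}
If $f$ is a nonzero polynomial with integer coefficients, and $\mathcal L(f)$ is the sum of their ordinary absolute values, then
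\begin{equation}\label{ineq-height}
\h\bigl(f(\gamma_1,\dots,\gamma_R)\bigr)\le\log\mathcal L(f)+\sum_{i=1}^R(\deg_{X_i}f)\,\h(\gamma_i)
\end{equation}
(cf.~\cite[Ch.\,3]{Wa1}).

A polynomial in $X,Y$ has \emph{bidegree at most $(K,T)$} if its degree is at most $K$ in $X$ and at most $T$ in $Y$.
We put $E_k(z)=\sum_{j=0}^kz^j/j!$.
The constants implied by $\ll$ are effectively computable and depend only on the parameters shown as subscripts.

\section{Preparations for the proofs of theorems}\label{sec-prep}

\begin{lem}\label{lem-taylor}
Let $m$ and $k\ge0$ be integers, $z\in\Omega$ and $0<\eta\le1/2.$
If
\[
4\max\Bigl\{1,\frac{|m|_\infty}{k+1}\Bigr\}\,|z|\le\eta,
\]
then $|E_k(mz)\exp(-mz)-1|\le\eta^{k+1}.$
\end{lem}

\begin{proof}
If $\Omega=\mathbb C$, then $|mz|\le\eta(k+1)/4\le(k+1)/8$.
The left side is therefore at most
\[
\frac{|mz|^{k+1}}{(k+1)!}\,\e^{2|mz|}\le\bigl(\e^{5/4}\eta/4\bigr)^{k+1}\le\eta^{k+1}.
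\]
If $\Omega=\mathbb C_p$, then $|mz|\le\eta/4$.
Hence $|\exp(-mz)|=1$, and $|(mz)^j/j!|\le(\eta/2)^j$ for all $j$.
\end{proof}

The next lemma says that algebraic numbers of small height which are well approximated by the values of a polynomial satisfy an exact relation.

\begin{lem}\label{lem-det}
Let $K,T\ge0$ be integers, and let $V$ be a real number with
\[
R:=2(2K+1)(2T+1)\le\e^V.
\]
Let $\mathbb K\subset\Omega$ be a number field of degree at most $D,$ and let $P\in\Omega[X,Y]$ have bidegree at most $(K,T).$
Let $\mathcal X\subset\mathbb Z\times\mathbb Z\times\mathbb K$ be a finite set, each element $(n,r,\gamma)$ of which satisfies
\[
\h(\gamma)\le V,\qquad
\max_{\substack{0\le k\le2K\\0\le t\le2T}}\biggl|\binom nk\binom rt\biggr|_\infty\le\e^V,\qquad
|\gamma-P(n,r)|\le\e^{-50DV}.
\]
Then there are polynomials $A,B\in\mathbb K[X,Y]$ of bidegree at most $(2K,2T),$ not both zero, such that $A(n,r)+B(n,r)\gamma=0$ for all $(n,r,\gamma)\in\mathcal X.$
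\end{lem}

\begin{proof}
Consider the matrix with entries $\binom nk\binom rt\gamma^j$.
Its rows are indexed by $\mathcal X$, and its $R$ columns by the triples $(k,t,j)$ with $0\le k\le2K$, $0\le t\le2T$ and $j\in\{0,1\}$.
We must show that its rank is less than $R$.
Suppose that it has a nonzero minor $\mathcal D$ of order $R$.

This minor is the value, at $R$ of the numbers $\gamma$, of a polynomial $f$ with integer coefficients which has degree at most $1$ in each variable and satisfies $\mathcal L(f)\le R!\,\e^{RV}\le\e^{2RV}$.
By \eqref{ineq-height} and \eqref{ineq-liouville},
\begin{equation}\label{ineq-detlow}
\log|\mathcal D|\ge-3DRV.
\end{equation}

On the other hand, each entry has absolute value at most $\e^{(1+D)V}$.
If $k\le K$ and $t\le T$, then $\binom Xk\binom YtP(X,Y)$ is a linear combination over $\Omega$ of the polynomials $\binom X{k'}\binom Y{t'}$ with $k'\le2K$ and $t'\le2T$.
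Subtract the corresponding combination of the columns with $j=0$ from the column $(k,t,1)$.
The entries of that column become
\[
\binom nk\binom rt\bigl(\gamma-P(n,r)\bigr),
\]
and have absolute value at most $\e^{V-50DV}$.
This can be done for $(K+1)(T+1)\ge R/8$ columns without changing $\mathcal D$.
Therefore
\[
\log|\mathcal D|\le RV+(1+D)RV-\tfrac{50}{8}DRV<-3DRV,
\]
which contradicts \eqref{ineq-detlow}.
\end{proof}

We call the lines $X={\rm const}$ vertical, and the lines $Y={\rm const}$ horizontal.

\begin{lem}\label{lem-zero}
Let $\Sigma$ be a nonempty finite subset of $\mathbb Z^2.$
Assume that a nonzero polynomial $Q\in\Omega[X,Y]$ of bidegree at most $(K',T')$ vanishes on $\Sigma+\Sigma.$
Then at least one of the following holds.
\begin{itemize}
\item[\rm(i)] $\#\Sigma\le2K'T'.$
\item[\rm(ii)] $\Sigma$ is covered by $K'$ vertical lines.
\item[\rm(iii)] $\Sigma$ is covered by $T'$ parallel lines which are not vertical.
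\end{itemize}
\end{lem}

\begin{proof}
The translates of $Q$ by the elements of $\Sigma$ all vanish on $\Sigma$.
If they have no common factor, then any one of them is coprime to a generic linear combination of them.
In this case (i) follows from B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$.

Otherwise there is an irreducible curve $\Gamma\subset\Omega^2$ such that $Q$ vanishes on $\Gamma+z$ for every $z\in\Sigma$.
The zero set of $Q$ contains at most $K'$ vertical lines and at most $T'$ other irreducible curves.
If $\Gamma$ is a line, this gives (ii) or (iii).
If $\Gamma$ is not a line, then its translates are distinct, because a curve stable under a nonzero translation contains infinitely many collinear points.
Then $\#\Sigma\le T'$, and (iii) holds.
\end{proof}

\section{First part of proof of the gap principle}\label{sec-gap1}

The following proposition is the basis of all our results.

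\begin{prop}[Gap principle]\label{prop-gap}
Let $D$ be a positive integer, $0<\delta\le1$ and $\theta\ge1.$
Put
\[
M=(2500D/\delta)^6.
\]
For $i=1,2,$ let $u_i,w_i$ be relatively prime positive integers, let $U_i$ be a positive number, and let $\lambda_i,\tau_i\in\Omega,$ with $|\lambda_i|,|\tau_i|<1/2$ if $\Omega=\mathbb C_p.$
Assume that the four numbers
\[
\alpha_i=\exp(w_i\lambda_i+\tau_i),\qquad\beta_i=\exp(u_i\lambda_i)
\]
lie in a number field of degree at most $D,$ and that
\begin{gather}
u_i\,\h(\alpha_i)\le U_i,\qquad\h(\beta_i)\le\theta u_i,\qquad\theta u_iw_i\le U_i,\label{hyp-height}\\
u_i\ge M,\qquad U_i\ge M\theta u_i,\label{hyp-large}\\
0<|\tau_i|\le\e^{-\delta U_i}.\label{hyp-small}
\end{gather}
Assume further that $U_1\le U_2$ and
\begin{equation}\label{hyp-close}
|\lambda_1-\lambda_2|\le\e^{-M\theta}.
\end{equation}
Then the following hold, where $\rho_i=\alpha_i^{u_i}\beta_i^{-w_i}.$
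\begin{itemize}
\item[\rm(i)] $U_2\le MU_1.$
\item[\rm(ii)] $\rho_1^{k_1}=\rho_2^{k_2}$ for some integers $k_1,k_2$ with $k_1\ne0.$
\end{itemize}
\end{prop}

In this section and the next one we keep these hypotheses, and put
\[
\sigma=\frac{\delta}{2500D},\qquad\mu=\lambda_1-\lambda_2.
\]
Thus $M=\sigma^{-6}$.
Since $\delta U_i\ge\delta Mu_i\ge8u_i$, we have
\begin{equation}\label{ineq-utau}
4u_i|\tau_i|\le\e^{-\delta U_i/2}\le1/2.
\end{equation}
In particular, $\rho_i=\exp(u_i\tau_i)\ne1$.

\subsection{An auxiliary polynomial}
Let $G$ be the group of all $\chi=(r_1,s_1,r_2,s_2)$ in $\mathbb Z^4$ such that
\[
r_1w_1+s_1u_1=r_2w_2+s_2u_2.
\]
Denote this common value by $n(\chi)$, and put
\[
z(\chi)=\bigl(n(\chi),r_1\bigr),\qquad
\gamma(\chi)=\alpha_1^{r_1}\beta_1^{s_1}\alpha_2^{-r_2}\beta_2^{-s_2}.
\]
Then $z$ and $\gamma$ are homomorphisms, and
\begin{equation}\label{eq-gamma}
\gamma(\chi)=\exp\bigl(n(\chi)\mu\bigr)\exp(r_1\tau_1)\exp(-r_2\tau_2).
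\end{equation}
We measure the elements of $G$ by the norm
\[
\ell(\chi)=\max_{i=1,2}\,\max\bigl\{|r_i|_\infty\,U_i/u_i,\ |s_i|_\infty\,\theta u_i\bigr\}.
\]
By \eqref{hyp-height},
\begin{equation}\label{ineq-norm}
\h\bigl(\gamma(\chi)\bigr)\le4\,\ell(\chi),\qquad|n(\chi)|_\infty\le2\,\ell(\chi)/\theta.
\end{equation}

Let $U$ be one of $U_1$ and $U_2$, to be chosen later, and put
\[
K=\lfloor\sigma^5U/\theta\rfloor,\qquad T=\lceil U/U_1\rceil-1.
\]
Then $T\le U/U_1\le T+1$, and $T=0$ if $U=U_1$.

\begin{lem}\label{lem-key}
Assume that there is $\chi_0\in G$ with $\ell(\chi_0)\le\sigma U$ and $\gamma(\chi_0)\ne1.$
Then some nonzero polynomial $Q\in\Omega[X,Y]$ of bidegree at most $(4K,4T)$ vanishes at $z(\chi)$ for all $\chi\in G$ with $\ell(\chi)\le4\sigma U.$
\end{lem}

\begin{proof}
We apply Lemma \ref{lem-det} to the set of triples $(n(\chi),r_1,\gamma(\chi))$ with $\ell(\chi)\le5\sigma U$, taking
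\[
V=20\sigma U,\qquad P(X,Y)=E_K(\mu X)\,E_T(\tau_1Y).
\]
Since $U\ge M^2$, we have $V\ge20\sqrt U$, and so $R\le2(2U+1)^2\le\e^V$.
Let $\ell(\chi)\le5\sigma U$, and write $n=n(\chi)$ and $\gamma=\gamma(\chi)$.
By \eqref{ineq-norm} and the definition of $\ell$,
\[
\h(\gamma)\le V,\quad|n|_\infty\le10\sigma U/\theta,\quad|r_1|_\infty\le(T+1)u_1,\quad|r_2|_\infty\le u_2.
\]
For $k\le2K$ we have $\bigl|\binom nk\bigr|_\infty\le2^{|n|_\infty+k}\le\e^{11\sigma U}$.
If $T\ge1$ and $t\le2T$, then \eqref{hyp-large} gives
\[
\biggl|\binom{r_1}t\biggr|_\infty\le\binom{|r_1|_\infty+2T}{2T}\le\bigl(\e\,(u_1+1)\bigr)^{2T}\le\e^{4u_1U/U_1}\le\e^{\sigma U}.
\]
If $T=0$, this binomial coefficient equals $1$.
Thus the second condition of Lemma \ref{lem-det} holds.

For the third condition we use Lemma \ref{lem-taylor} three times, with $(m,z,k,\eta)$ equal to
\[
(n,\mu,K,\e^{-M\theta/2}),\qquad(r_1,\tau_1,T,\e^{-\delta U_1/2}),\qquad(-r_2,\tau_2,0,\e^{-\delta U_2/2}).
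\]
The first choice is allowed by \eqref{hyp-close}, because $|n|_\infty/(K+1)\le10\sigma^{-4}$ and $40\sigma^{-4}\le\e^{M/2}$.
The other two are allowed by \eqref{ineq-utau}.
In all three cases $\eta^{k+1}\le\e^{-\delta U/2}$, since
\[
M\theta(K+1)\ge U,\qquad(T+1)U_1\ge U,\qquad U_2\ge U.
\]
By \eqref{eq-gamma}, the quotient $P(n,r_1)/\gamma$ is therefore a product of three factors, each within $\e^{-\delta U/2}$ of $1$.
As $|\gamma|\le\e^{DV}$ and $\delta U/2=62.5\,DV$, we obtain
\[
|\gamma-P(n,r_1)|\le7\,\e^{DV-\delta U/2}\le\e^{-50DV}.
\]

Lemma \ref{lem-det} now gives polynomials $A,B$ of bidegree at most $(2K,2T)$, not both zero, with
\[
A\bigl(z(\chi)\bigr)+B\bigl(z(\chi)\bigr)\gamma(\chi)=0\qquad\text{whenever }\ell(\chi)\le5\sigma U.
\]
If one of $A,B$ is zero, we take the other as $Q$.
Otherwise we put $z_0=z(\chi_0)$ and
\[
Q(z)=\gamma(\chi_0)\,A(z)\,B(z+z_0)-A(z+z_0)\,B(z).
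\]
The relations at $\chi$ and at $\chi+\chi_0$ show that $Q(z(\chi))=0$ when $\ell(\chi)\le4\sigma U$.
The homogeneous part of $Q$ of degree $\deg AB$ is $\gamma(\chi_0)-1$ times that of $AB$, so $Q\ne0$.
\end{proof}

We also need a supply of values of $n(\chi)$.
For an index $i$ with $U\le U_i$, let
\[
\mathcal B_i=\Bigl\{(r,s)\in\mathbb Z^2:\ 0\le r<\frac{\sigma Uu_i}{U_i},\ \ 0\le s<\frac{\sigma U}{\theta u_i}\Bigr\},
\]
and let $\mathcal N_i$ be the image of $\mathcal B_i$ under the map $(r,s)\mapsto rw_i+su_i$.
This map is injective on $\mathcal B_i$, since $0\le r<u_i$ and $\gcd(u_i,w_i)=1$.
Hence
\begin{equation}\label{ineq-N}
\#\mathcal N_i\ge\frac{\sigma^2U^2}{\theta U_i},\qquad\mathcal N_i\subset[\,0,2\sigma U/\theta\,).
\end{equation}

\subsection{Forms of very different sizes}
The next lemma proves assertion (i) of Proposition \ref{prop-gap}.

\begin{lem}\label{lem-far}
$U_2<U_1/\sigma.$
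\end{lem}

\begin{proof}
Suppose that $U_2\ge U_1/\sigma$.
Take $U=U_2$, and put $L=\lfloor\sigma U/U_1\rfloor$.
Then $L\ge1$ and $T\le2L/\sigma$.
The element $\chi_0=(u_1,-w_1,0,0)$ has $\ell(\chi_0)=U_1\le\sigma U$ and $\gamma(\chi_0)=\rho_1\ne1$.
Let $Q$ be the polynomial given by Lemma \ref{lem-key}, and put
\[
\Sigma=\bigl\{(n,r)\in\mathbb Z^2:\ n\in\mathcal N_2,\ \ 0\le r<Lu_1,\ \ rw_1\equiv n\!\!\pmod{u_1}\bigr\}.
\]
By \eqref{ineq-N},
\[
\#\Sigma=L\cdot\#\mathcal N_2,\qquad\#\mathcal N_2\ge\sigma^2U/\theta.
\]

Each $(n,r)\in\Sigma$ equals $z(\chi)$ for an element $\chi=(r,s_1,r_2,s_2)$ of $G$ with $(r_2,s_2)\in\mathcal B_2$.
Here $rU_1/u_1\le LU_1\le\sigma U$, and
\[
|s_1|_\infty\,\theta u_1=\theta\,|n-rw_1|_\infty\le\max\{2\sigma U,\,LU_1\}=2\sigma U.
\]
Thus $\ell(\chi)\le2\sigma U$, and $Q$ vanishes on $\Sigma+\Sigma$.
We show that none of the alternatives of Lemma \ref{lem-zero}, with $(K',T')=(4K,4T)$, can occur.

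Alternative (i) fails because $32KT\le64\sigma^4LU/\theta<\#\Sigma$.
Alternative (ii) fails because $4K<\#\mathcal N_2$.

A line which is not horizontal contains at most $Lu_1$ points of $\Sigma$.
By \eqref{hyp-large}, the number of such lines needed to cover $\Sigma$ is at least
\[
\frac{\#\mathcal N_2}{u_1}\ge\frac{\sigma^2U}{\theta u_1}\ge\frac{\sigma^2MU}{U_1}>4T.
\]

It remains to exclude that $\Sigma$ lies on $4T$ horizontal lines.
Let $m$ be the number of residue classes modulo $u_1$ met by $\mathcal N_2$.
The second coordinate takes exactly $Lm$ values on $\Sigma$, so we would have $m\le4T/L\le8/\sigma$.
By \eqref{hyp-large}, both $\sigma u_2$ and $\sigma U/(\theta u_2)$ are at least $\sigma M>m$.
Hence $\mathcal N_2$ contains $jw_2$ and $ju_2$ for $0\le j\le m$.
It follows that $u_2$ and $w_2$ have order at most $m$ in the additive group $\mathbb Z/u_1\mathbb Z$.
Being coprime, they generate this group.
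Therefore $u_1\le m^2\le64\sigma^{-2}<M$, contrary to \eqref{hyp-large}.
\end{proof}

\section{Second part of proof of the gap principle}\label{sec-gap2}

Here we prove assertion (ii) of Proposition \ref{prop-gap}, which is needed only for Theorem \ref{th-count}.
Take $U=U_1$, so that $T=0$.
By \eqref{ineq-N} and Lemma \ref{lem-far},
\[
\#\mathcal N_1\ge\sigma^2U/\theta,\qquad\#\mathcal N_2\ge\sigma^3U/\theta.
\]
The differences $n_1-n_2$ with $n_i\in\mathcal N_i$ take at most $4\sigma U/\theta+1\le5\sigma U/\theta$ values.
Some value is therefore taken at least $\sigma^4U/(5\theta)$ times.
Subtract one of the corresponding elements of $\mathcal B_1\times\mathcal B_2$ from all of them.
We obtain a set $\mathcal S\subset G$ on which $n(\chi)$ is injective, with
\[
\#\mathcal S\ge\frac{\sigma^4U}{5\theta}>4K,\qquad\ell(\chi)\le\sigma U\quad(\chi\in\mathcal S).
\]

If $\gamma(\chi_0)\ne1$ for some $\chi_0\in\mathcal S$, then Lemma \ref{lem-key} gives a nonzero polynomial in $X$ alone, of degree at most $4K$, with more than $4K$ zeros.
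Hence $\gamma(\chi)=1$ for all $\chi\in\mathcal S$.

The projections $(r_1,s_1)$ of the elements of $\mathcal S$ are distinct, and they lie in a translate of $\mathcal B_1$.
By \eqref{hyp-large}, the number of points of $\mathcal B_1$ on a line is at most
\[
\sigma\max\Bigl\{u_1,\frac{U}{\theta u_1}\Bigr\}+1\le\frac{U}{M\theta}<\#\mathcal S.
\]
So there are $\chi,\chi'\in\mathcal S$ whose projections are linearly independent.
Put
\[
\chi''=n(\chi')\chi-n(\chi)\chi'.
\]
Since $n(\chi)\ne n(\chi')$, the projection of $\chi''$ is nonzero.
Also $n(\chi'')=0$, so that
\[
\chi''=(k_1u_1,-k_1w_1,k_2u_2,-k_2w_2)
\]
for some integers $k_1\ne0$ and $k_2$.
Finally, $1=\gamma(\chi'')=\rho_1^{k_1}\rho_2^{-k_2}$.
This completes the proof of Proposition \ref{prop-gap}.

\section{Proof of Theorem \ref{th-logs}}\label{sec-logs}

We treat both assertions together, with $\Omega=\mathbb C$ in (i) and $\Omega=\mathbb C_p$ in (ii).
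We may assume that $\varepsilon\le1$.
If the assertion is false, there is an infinite sequence of counterexamples along which $\min\{H_1,H_2\}\to\infty$.
Below we discard finitely many of its terms whenever necessary.

In case (i), put $g=1$ and $l_j=\log\alpha_j$.
In case (ii), all the numbers $\alpha_j$ lie in one finite extension $\mathbb F$ of $\mathbb Q_p$, because $\mathbb Q_p$ has only finitely many extensions of degree at most $D$ in $\mathbb C_p$.
Choose a positive integer $g$ such that $|\alpha^g-1|<1/2$ for every unit $\alpha$ of $\mathbb F$.
Put $l_j=\log(\alpha_j^g)\in\mathbb F$, so that $|l_j|<1/2$.
Then
\[
|b_1l_1-b_2l_2|=\bigl|(\alpha_1^{b_1}\alpha_2^{-b_2})^g-1\bigr|\le\bigl|\alpha_1^{b_1}\alpha_2^{-b_2}-1\bigr|.
\]
Thus, in both cases, $\exp l_j=\alpha_j^g$, and $\varLambda=b_1l_1-b_2l_2$ satisfies
\[
0<|\varLambda|\le\e^{-\varepsilon H_1H_2}.
\]
Since $b_1,b_2\le H_1H_2/\varepsilon$, it follows that
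\begin{equation}\label{ineq-divide}
0<|\varLambda/m|\le\e^{-\varepsilon H_1H_2/2}
\end{equation}
for every positive divisor $m$ of $b_1$ or $b_2$.

Put $d=\gcd(b_1,b_2)$, $u=b_1/d$ and $w=b_2/d$.
The number
\[
\exp(\varLambda/d)-1=\alpha_1^{gu}\alpha_2^{-gw}-1
\]
is nonzero, and its absolute value is at most $2|\varLambda/d|$.
By \eqref{ineq-liouville} and \eqref{ineq-divide},
\[
\varepsilon H_1H_2/2\le D\,(guH_1+gwH_2+2\log2).
\]
Hence one of $u/H_2$ and $w/H_1$ is at least $\varepsilon/(5Dg)$.
Exchanging the two indices if necessary, we may assume that
\begin{equation}\label{ineq-ularge}
u\ge\frac{\varepsilon H_2}{5Dg}.
\end{equation}

Define constants $\theta$ and $\delta$ by
\[
\theta=\frac{5Dg^2}{\varepsilon},\qquad\delta=\frac{\varepsilon^3}{2\theta},
\]
and attach to each term of the sequence the numbers
\[
\lambda=\frac{l_2}{u},\qquad\tau=l_1-w\lambda=\frac{\varLambda}{b_1},\qquad U=\frac{\theta H_1H_2}{\varepsilon^2}.
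\]
In case (i) we have $|\lambda|\le H_2/u\le\theta$.
In case (ii) we have $\lambda\in\mathbb F$, and both $u\lambda=l_2$ and $w\lambda=l_1-\tau$ have absolute value less than $1/2$.
As $\gcd(u,w)=1$, this gives $|\lambda|<1/2$.
In either case, $\lambda$ stays in a compact set, and
\[
\exp(w\lambda+\tau)=\alpha_1^g,\qquad\exp(u\lambda)=\alpha_2^g.
\]

We check the hypotheses of Proposition \ref{prop-gap}, with $D^2$ in place of $D$, for any two terms of the sequence.
Condition \eqref{hyp-height} follows from \eqref{ineq-ularge} and the inequalities $u\le H_2/\varepsilon$ and $w\le H_1/\varepsilon$.
Condition \eqref{hyp-large} holds because $u\to\infty$ by \eqref{ineq-ularge}, and $U/(\theta u)\ge H_1\to\infty$.
Condition \eqref{hyp-small} is \eqref{ineq-divide} with $m=b_1$.

By compactness, there is an infinite subsequence in which any two values of $\lambda$ differ by at most $\e^{-M\theta}$.
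By Proposition \ref{prop-gap}\,(i), the numbers $U$ are bounded along this subsequence.
This contradicts $H_1H_2\to\infty$, and the theorem is proved.

\section{Tools: linear forms in logarithms and finiteness theorems}\label{sec-tools}

In the applications, known results take care of two boundary cases: the case where $\xi$ is close to $1$, and the case where one base is bounded.

The first inequality below is due to Waldschmidt \cite{Wa1} (see also Gouillon \cite{Go}), and the second to Bugeaud and Laurent \cite{BuLa}.
Both are recalled in \cite[Sec.\,1]{Bu}.

\begin{prop}\label{prop-baker}
Let $\alpha_1,\alpha_2$ be multiplicatively independent positive rational numbers, and let $H_j\ge\max\{\h(\alpha_j),1\}.$
Let $b_1,b_2$ be positive integers, and put $b'=b_1/H_2+b_2/H_1.$
Then
\[
-\log|b_1\log\alpha_1-b_2\log\alpha_2|\le c_0\,H_1H_2\log(3+b'),
\]
and, for any prime $p$ with $|\alpha_1|_p=|\alpha_2|_p=1,$
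\[
-\log\bigl|\alpha_1^{b_1}\alpha_2^{-b_2}-1\bigr|_p\le c_p\,H_1H_2\log^2(3+b').
\]
Here $c_0$ is absolute, $c_p$ depends only on $p,$ and both are effectively computable.
\end{prop}

\begin{rem}\label{rem-allb}\rm
In the setting of Proposition \ref{prop-baker}, for any $\varepsilon>0$ one has
\[
\log|b_1\log\alpha_1-b_2\log\alpha_2|>-\varepsilon H_1H_2\log^2(3+b')
\]
for all $b_1,b_2$, provided that $\min\{H_1,H_2\}$ is large in terms of $\varepsilon$ alone.
Indeed, Proposition \ref{prop-baker} gives this when $\log(3+b')>c_0/\varepsilon$, and Theorem \ref{th-logs} gives it otherwise.
This is the shape of the estimate in \cite{La2}, with the numerical constant replaced by $\varepsilon$.
\end{rem}

The next result is a special case of the theorem of Ridout \cite{Ri}.

\begin{prop}\label{prop-ridout}
Let $\zeta$ be a real algebraic number, $b\ge2$ an integer and $\varepsilon>0.$
Then there are only finitely many pairs of integers $a$ and $k\ge0$ with $0<|a-\zeta b^k|<b^{-\varepsilon k}.$
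\end{prop}

We also use the theorem of Siegel, in the form due to Mahler and Lang (cf.~\cite[Ch.\,8]{Lang2}).

\begin{prop}\label{prop-siegel}
An absolutely irreducible affine curve of positive genus over $\mathbb Q$ has only finitely many rational points whose coordinates have denominators composed of primes from a given finite set.
\end{prop}

\section{Proofs of Theorems \ref{th-pillai} and \ref{th-abc}}\label{sec-pillai}

\begin{lem}\label{lem-exponents}
Let $\delta>0,$ and let $v$ be either $\infty$ or a prime.
Let $a,b>1$ be multiplicatively independent integers, not divisible by $v$ if $v$ is a prime.
Let $x,y$ be positive integers such that
\[
|a^xb^{-y}-1|_v\le N^{-\delta}\le1/4.
\]
Then the following hold.
\begin{itemize}
\item[\rm(i)] $xy\ll_{\delta,v}\log N.$
\item[\rm(ii)] If $N\le C^{xy},$ then $\min\{x,y\}$ is bounded in terms of $\delta,v$ and $C.$
\end{itemize}
\end{lem}

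\begin{proof}
If $v=\infty$, then $|x\log a-y\log b|\le2N^{-\delta}\le N^{-\delta/2}$.
For any $v$, take
\[
(\alpha_1,\alpha_2)=(a,b),\quad(b_1,b_2)=(x,y),\quad H_1=\frac{2\log N}{x},\quad H_2=\frac{2\log N}{y}.
\]
Then $H_1\ge2\log a>1$ and $H_2\ge2\log b>1$.
Moreover,
\[
b'=\frac{xy}{\log N},\qquad H_1H_2=\frac{4\log N}{b'}.
\]

(i) Proposition \ref{prop-baker} gives $\delta\ll_v\log^2(3+b')/b'$.
Hence $b'\le B$ for some effectively computable $B=B(\delta,v)$.

(ii) We have $H_1\ge2y/B$, $H_2\ge2x/B$ and $H_1H_2\le4\log C\,\log N$.
Apply Theorem \ref{th-logs} with $D=1$ and
\[
\varepsilon=\min\Bigl\{\frac1B,\ \frac{\delta}{8\log C}\Bigr\}.
\]
If $\min\{x,y\}$ is large enough, we find that $|x\log a-y\log b|$ (for $v=\infty$) or $|a^xb^{-y}-1|_v$ (for $v$ prime) exceeds $N^{-\delta/2}$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th-pillai}$]
Consider a solution of \eqref{ineq-LW} with $N\le C^{xy}$.
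We may assume that $N^{-\varepsilon}\le1/4$.
Then $a$ and $b$ are multiplicatively independent, since otherwise $|a^x-b^y|\ge N/2$.
After ordering the two powers so that $N=b^y$, we see from Lemma \ref{lem-exponents}\,(ii), with $v=\infty$ and $\delta=\varepsilon$, that $\min\{x,y\}$ is bounded.

We now drop this ordering, and assume by symmetry that $x$ is bounded.
Then $b\le C^x$ is bounded too.
So we may fix $b$, $x$ and the remainder $r$ in the division $y=kx+r$.
Since
\[
|a^x-b^y|\ge|a-b^{y/x}|\,N^{1-1/x},
\]
inequality \eqref{ineq-LW} yields
\[
0<|a-b^{r/x}b^k|<N^{-\varepsilon}\le b^{-\varepsilon k}.
\]
By Proposition \ref{prop-ridout}, there are only finitely many possibilities for $a$ and $k$.
This proves the first assertion.

For the second one, note that $a\le C^y$ means $N\le C^{xy}$.
The case $x=y=2$ is trivial.
Otherwise $1-1/x-1/y\ge1/6$, and a solution of \eqref{eq-pillai} with $N>c^{12}$ satisfies \eqref{ineq-LW} with $\varepsilon=1/12$.
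\end{proof}

\begin{proof}[Proof of Theorem $\ref{th-abc}$]
Let $m=a^x\pm b^y$ have all of its prime factors in $S$.
We may assume that $N$ is large.
If $|m|<N^{1/2}$, then the sign is minus, and $\min\{x,y\}$ is bounded by Lemma \ref{lem-exponents}\,(ii) with $v=\infty$, as above.
Otherwise, some $p\in S$ satisfies $|m|_p\le N^{-1/(2\#S)}$.
This prime does not divide $ab$, because $\gcd(a,b)=1$.
Hence
\[
|a^{2x}b^{-2y}-1|_p\le|m|_p\le(N^2)^{-1/(4\#S)}.
\]
Lemma \ref{lem-exponents}\,(ii), applied with $v=p$ and the exponents $2x,2y$, again shows that $\min\{x,y\}$ is bounded.

As before, we may now fix $b$, $x$ and the remainder $r$ in $y=kx+r$.
Let $S'$ consist of the primes in $S$ and the prime factors of $b$.
Write $m/b^y=qY^3$, where $Y$ is a rational $S'$-unit and $q$ belongs to a finite set of nonzero integers.
With $X=a/b^k$, we have
\[
qY^3=b^{-r}X^x\pm1.
\]
Since $x\ge2$, this curve has positive genus.
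By Proposition \ref{prop-siegel}, there are only finitely many values of $X$.
Each of them determines $a$ and $k$, as $\gcd(a,b)=1$.
\end{proof}

\section{Proof of Theorem \ref{th-count}}\label{sec-count}

Consider a pair as in the theorem, with $a^x<b^y=N$, and fix one representation of it with $\min\{x,y\}\ge\kappa$ and $N\le C^{xy}$.
Taking $\kappa$ large, we may assume that $N^{-\delta}\le1/4$.
We shall use the following observation twice.
If $a^x$ and $b^y$ are both $k$-th powers, then $b^y-a^x\ge N^{1-1/k}$, and so
\begin{equation}\label{ineq-k}
k\le1/\delta.
\end{equation}

In particular, $d=\gcd(x,y)\le1/\delta$.
Put
\[
u=\frac xd,\quad w=\frac yd,\quad\lambda=\frac{\log b}{u},\quad\tau=\log a-w\lambda,\quad\theta=\lceil\lambda\rceil,\quad U=\theta uw.
\]
Then $\exp(w\lambda+\tau)=a$ and $\exp(u\lambda)=b$.
Since $\lambda=d\log N/(xy)$, Lemma \ref{lem-exponents}\,(i) gives
\[
c_1\le\lambda\le\delta^{-1}\log C,
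\]
where $c_1=c_1(\delta)$ is effectively computable and $0<c_1\le1/2$.
It follows that $\lambda\ge c_1\theta$, and therefore
\[
\log N\ge w\log b=\lambda uw\ge c_1U.
\]

Condition \eqref{hyp-height} holds because $u\log a<w\log b\le U$ and $\log b\le\theta u$.
Also,
\[
0<|\tau|=\frac{|x\log a-y\log b|}{x}\le N^{-\delta}\le\e^{-c_1\delta U}.
\]
Let $M$ be the constant of Proposition \ref{prop-gap} for $D=1$ and with $c_1\delta$ in place of $\delta$.
If $\kappa\ge M/\delta$, then $u,w\ge M$, and so \eqref{hyp-large} holds.

Put $\Theta=\lceil\delta^{-1}\log C\rceil$.
For each integer $\theta$ with $1\le\theta\le\Theta$, cut the interval $(\theta-1,\theta]$ into $\lceil\e^{M\theta}\rceil$ intervals of equal length.
By Proposition \ref{prop-gap}\,(ii), if the numbers $\lambda$ of two pairs lie in the same small interval, then their quotients $b^y/a^x$ are multiplicatively dependent.
Thus all the quotients belonging to one small interval have the form $\rho^k$, with a single rational number $\rho>1$ and positive integers $k$.

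Since $\gcd(a,b)=1$, the quotient determines the pair, and both members of the pair are $k$-th powers.
By \eqref{ineq-k}, each small interval accounts for at most $1/\delta$ pairs.
The total number of pairs is therefore at most $2\delta^{-1}\Theta\,\e^{M\Theta}$.
As $C\ge2$ and $\Theta\le3\delta^{-1}\log C$, this is at most $C^\kappa$ for an effectively computable $\kappa=\kappa(\delta)$.

\section{Proof of Theorem \ref{th-mahler}}\label{sec-mahler}

Put
\[
\varepsilon_1=\min\Bigl\{\frac12,\ \frac{\varepsilon}{2\log(3C)}\Bigr\}.
\]
Choose $H_0\ge\max\{1,\log C\}$ such that Theorem \ref{th-logs}\,(i), with $D=1$ and $\varepsilon_1$ in place of $\varepsilon$, applies whenever $\min\{H_1,H_2\}\ge H_0$.
Only finitely many of the fractions $r/s$ under consideration have $\log s<H_0$.
For these, the assertion is the theorem of Mahler \cite{Ma} quoted in the introduction.

Assume that $\log s\ge H_0$ and $n\ge H_0$.
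Let $m$ be an integer nearest to $(r/s)^n$, so that $1\le m\le2C^n$.
The number $\varLambda=n\log(r/s)-\log m$ is nonzero, because $s\ge2$ and $\gcd(r,s)=1$.
By the mean value theorem, $|\varLambda|\le\|(r/s)^n\|$.
We apply Theorem \ref{th-logs}\,(i) with
\[
(\alpha_1,\alpha_2)=(r/s,m),\quad(b_1,b_2)=(n,1),\quad H_1=\log r,\quad H_2=n\log(3C).
\]
Here $b'\le2$, and $\log r\le\log(Cs)\le2\log s$.
It follows that
\[
\log\bigl\|(r/s)^n\bigr\|>-\varepsilon_1\,n\log(3C)\log r\ge-\varepsilon n\log s,
\]
as asserted.

\section{Open problem}\label{sec-open}

Proposition \ref{prop-gap} shows that the numbers $\xi$ attached to different pairs of nearby perfect powers repel each other.
This forces $\xi\to\infty$ along any infinite sequence of solutions to equation \eqref{eq-pillai}.
It cannot exclude one isolated solution, and for this reason it gives no rate of growth of $\xi$ in terms of the exponents.
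A natural next step towards Conjecture \ref{conj-pillai} is the following.

\begin{prob}
Let $c>1$ be a fixed integer and let $A>0.$
Prove that equation \eqref{eq-pillai} has only finitely many solutions in integers $a,b,x,y>1$ with $\xi\le(xy)^A.$
\end{prob}

\begin{thebibliography}{99}

\bibitem{BaCo}
A. Baker and J. Coates, \emph{Fractional parts of powers of rationals}, Math. Proc. Cambridge Philos. Soc. \textbf{77} (1975), 269--279.

\bibitem{Be}
M. A. Bennett, \emph{On some exponential equations of S. S. Pillai}, Canad. J. Math. \textbf{53} (2001), 897--922.

\bibitem{BiBuMi}
Yu. Bilu, Y. Bugeaud and M. Mignotte, \emph{The Problem of Catalan}, Springer, 2014.

\bibitem{Bu}
Y. Bugeaud, \emph{$B'$}, arXiv:2209.00275.

\bibitem{Bu2}
Y. Bugeaud, \emph{On the difference between perfect powers and integral $S$-units}, arXiv:2604.27490.

\bibitem{BuLa}
Y. Bugeaud and M. Laurent, \emph{Minoration effective de la distance $p$-adique entre puissances de nombres alg\'ebriques}, J. Number Theory \textbf{61} (1996), 311--342.

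\bibitem{Ch}
G. V. Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem{Fe}
N. I. Fel'dman, \emph{An improvement of the estimate of a linear form in the logarithms of algebraic numbers} (Russian), Mat. Sb. \textbf{77} (1968), 423--436.

\bibitem{Go}
N. Gouillon, \emph{Explicit lower bounds for linear forms in two logarithms}, J. Th\'eor. Nombres Bordeaux \textbf{18} (2006), 125--146.

\bibitem{Lang}
S. Lang, \emph{Elliptic Curves: Diophantine Analysis}, Springer, 1978.

\bibitem{Lang2}
S. Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{La1}
M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem{La2}
M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants II}, Acta Arith. \textbf{133} (2008), 325--348.

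\bibitem{Lo}
J. H. Loxton, \emph{Some problems involving powers of integers}, Acta Arith. \textbf{46} (1986), 113--123.

\bibitem{Ma}
K. Mahler, \emph{On the fractional parts of the powers of a rational number II}, Mathematika \textbf{4} (1957), 122--124.

\bibitem{Mih}
P. Mih\u{a}ilescu, \emph{Primary cyclotomic units and a proof of Catalan's conjecture}, J. Reine Angew. Math. \textbf{572} (2004), 167--195.

\bibitem{MSS}
T. Miyazaki, R. Scott and R. Styer, \emph{Handling some Diophantine equation via Euclidean algorithm and its application to purely exponential equations}, arXiv:2604.18991.

\bibitem{Ph}
P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{Pi}
S. S. Pillai, \emph{On $a^x-b^y=c$}, J. Indian Math. Soc. (N.S.) \textbf{2} (1936), 119--122.

\bibitem{Ri}
D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{4} (1957), 125--131.

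\bibitem{Sh}
T. N. Shorey, \emph{Linear forms in the logarithms of algebraic numbers with small coefficients I}, J. Indian Math. Soc. (N.S.) \textbf{38} (1974), 271--284.

\bibitem{ShTi}
T. N. Shorey and R. Tijdeman, \emph{Exponential Diophantine Equations}, Cambridge University Press, 1986.

\bibitem{Ti}
R. Tijdeman, \emph{On the equation of Catalan}, Acta Arith. \textbf{29} (1976), 197--209.

\bibitem{Wa1}
M. Waldschmidt, \emph{Diophantine Approximation on Linear Algebraic Groups}, Springer, 2000.

\bibitem{Wa2}
M. Waldschmidt, \emph{Perfect powers: Pillai's works and their developments}, arXiv:0908.4031.

\end{thebibliography}

\end{document}
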